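# SMOOTH TRANSFER AND THE FUNDAMENTAL LEMMA FOR THE SHALIKA SUBGROUP OF $GL(2n)$

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We complete, in every rank, the geometric comparison in the relative trace formula of Friedberg and Jacquet. This formula relates Shalika periods on $GL(2n)$ to Whittaker periods on $SO(2n+1)$, or on $GSpin(2n+1)$ in the twisted case. We prove smooth transfer in both directions over every local field of characteristic zero, and the fundamental lemma for the whole Hecke algebra in every residual characteristic. All relevant double cosets are matched, including the singular ones, and the global trace identity follows. The proof realizes both families of Kloosterman integrals on one homogeneous space of $SO(4n)$ and joins them by exchanges of roots.

# CHAPTER I. INTRODUCTION AND STATEMENT OF RESULTS

## 1. Introduction

**(1.1)** Let $K$ be a number field, $G=GL(2n)$, and $G'$ the split group $SO(2n+1)$. A cuspidal representation of $G$ with trivial central character has a nonzero period over the Shalika subgroup $H$ exactly when its exterior square $L$-function has a pole at $s=1$ [JS]. Such representations are lifts from $G'$. Friedberg and Jacquet [FJ] proposed to study this lifting through an identity

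$$\int_{[N]}\int_{[H]}K_\Phi(n,h)\,\theta(n)\,\psi(h)^{-1}\,dh\,dn=\int_{[N']}\int_{[N']}K_{\Phi'}(n_1,n_2)\,\theta'(n_1n_2^{-1})\,dn_1\,dn_2. \tag{1}$$

Here $K_\Phi(g_1,g_2)=\sum_{\gamma\in G(K)}\Phi(g_1^{-1}\gamma g_2)$, $[H]=H(K)\backslash H(\mathbb A)$, and $\theta,\theta'$ are generic characters of the maximal unipotent subgroups $N,N'$. To obtain (1) for all test functions one needs a fundamental lemma at almost all places and smooth transfer at the others, both for all relevant double cosets.

**(1.2)** For $n=2$ and odd residual characteristic, the fundamental lemma for the unit element is the main theorem of [FJ]. Mao and Rallis [MR1] extended it to the Hecke algebra. The comparison in general rank is a case of a conjecture of Mao, Wan and Zhang [MWZ]. Recently Mao and Wan [MW] proved the fundamental lemma for all $n$ and the whole Hecke algebra, for the regular double cosets and in odd residual characteristic.

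In this paper we prove smooth transfer for all $n$ at all places, archimedean ones included. We also remove both restrictions from the fundamental lemma, by a method independent of [MW]. This establishes (1). The spectral expansion of (1) is not considered.

**(1.3)** The idea of deriving a trace identity from automorphic descent is due to Mao and Rallis [MR2], who treated the metaplectic group. Exchange of roots is a technique of Ginzburg, Rallis and Soudry [GRS]. Our auxiliary space is the generalized Shalika model of Jiang and Qin [JQ], whose relation to local descent is studied by Jiang, Nien and Qin [JNQ]. The main work here is to show that every exchange carries a single orbital integral to a single orbital integral, and to follow the representatives and the measures exactly.

**(1.4)** From now on $F$ is a local field of characteristic zero, with a nontrivial additive character $\psi$ and the self-dual measure. The symbol $\mathcal S$ denotes Schwartz functions; for nonarchimedean $F$ these are smooth and compactly supported. The *unramified situation* is that in which $F$ is nonarchimedean, with integers $\mathcal O$ and residue cardinality $q$, and $\psi$ has conductor $\mathcal O$. Groups of integral points then have volume 1.

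A *volume element* of a vector space is a generator of its top exterior power, up to sign. It determines a Haar measure on the space, and on the corresponding unipotent group if the space is a nilpotent Lie algebra. A rational subspace of a space with an integral structure has a *lattice volume element*, given by a basis of its integral points. We write $\bar a=2n+1-a$. A subscript $x$ denotes the stabilizer of $x$.

## 2. The Shalika Subgroup of $GL(2n)$: Relevant Double Cosets and Kloosterman Integrals

**(2.1)** Let $G=GL(W)$, where $W$ has basis $w_1,\dots,w_{2n}$. Let $N$ be the upper unitriangular group and $\theta(n)=\psi(\sum n_{a,a+1})$. Put

$$H=\left\{h=\begin{pmatrix}g&gM\\0&g\end{pmatrix}\right\},\qquad \ell(h)=\operatorname{tr}M,\qquad \psi(h)=\psi(\ell(h)).$$

This is the centralizer of $x_0=\begin{pmatrix}0&I_n\\0&0\end{pmatrix}$. Thus $G/H$ is the set $X$ of endomorphisms $x$ of rank $n$ with $x^2=0$, and $\ell$ gives a character $\ell_x$ of each centralizer. The Lie algebra of the centralizer consists of the elements $xM+Mx$ with $M\in\operatorname{End}W$, and $\ell_x(xM+Mx)=\operatorname{tr}M$. Hence $\operatorname{tr}(\xi\,\cdot)$ restricts to $\ell_x$ if and only if

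$$x\xi+\xi x=1. \tag{2}$$

The point $x$, or its double coset, is *relevant* if $\theta=\psi\circ\ell_x$ on $N_x$.

**(2.2)** A *type* is an integer $0\le k\le n$ together with a partition of $\{1,\dots,k\}$ into intervals, called *blocks*. For $a\le k$ let $a'$ be the mirror image of $a$ in its block. A *parameter* $t$ consists of elements $t_1,\dots,t_k\in F^\times$, constant on each block. We set $t_a=1$ for $a>k$. The type is *regular* if $k=n$ and all blocks are single points.

Let $S=\{1,\dots,k\}\cup\{k+2,k+4,\dots,2n-k\}$. Define $x=x(t)\in X$ by

$$xw_a=(-1)^{a-1}t_a\,w_{\overline{a'}}\ \ (a\le k),\qquad xw_a=w_{a-1}\ \ (a\in S,\ a>k),\qquad xw_a=0\ \ (a\notin S). \tag{3}$$

Let $\gamma(t)$ be the matrix whose columns are the $xw_a$ ($a\in S$) followed by the $w_a$ ($a\in S$). It conjugates $x_0$ to $x(t)$.

**PROPOSITION 2.1.** *As the type and the parameter vary, the $\gamma(t)$ represent each relevant double coset $N\gamma H$ exactly once.*

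PROOF. For $j\le n$ let $\Delta_j(x)$ be the lower left $j\times j$ minor, which is $N$-invariant. Put $W_j=\langle w_1,\dots,w_j\rangle$. If $\Delta_j(x)\ne0$, then

$$W=W_j\oplus(W_{2n-j}\cap x^{-1}W_{2n-j})\oplus xW_j. \tag{4}$$

After conjugation by $N$ this is the coordinate decomposition. Then $x$ consists of a corner block in $GL(j)$ and a middle block in the space $X$ of rank $n-j$. An element of $N$ carrying one such matrix to another respects (4), so it is block diagonal. Thus $x$ is relevant if and only if both blocks are. By the standard description of relevant double cosets in a split group [FJ, I.3.2], the relevant corner blocks are those in the first formula of (3).

By induction it remains to treat the case $\Delta_1=\dots=\Delta_n=0$. If $x$ is relevant, the linear forms defining $\theta$ and $\ell_x$ have a common extension. So there is a solution $\xi$ of (2) with $\xi w_a\equiv w_{a+1}$ modulo $W_a$. Conjugating by $N$, assume $w_a=\xi^{a-1}w_1$. Let $\lambda$ be the last coordinate and $c_i=\lambda(\xi^ixw_1)$. By (2), for any polynomial $p$,

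$$x\,p(\xi)=p(-\xi)\,x+p_1(\xi),\qquad \deg p_1<\deg p.$$

It follows that $\Delta_j=\pm\det(c_{a+b})_{0\le a,b<j}$. Hence $c_0=\dots=c_{n-1}=0$, that is, $xw_1=p(\xi)w_1$ with $\deg p<n$. The equation $x^2w_1=0$ gives $p(-\xi)p(\xi)w_1+p_1(\xi)w_1=0$, which forces $p=0$.

Now (2) shows that $x$ is the point (3) with $k=0$. That point is relevant, because the shift $w_a\mapsto w_{a+1}$ satisfies (2). ∎

**(2.3)** The proof shows that $N_{x(t)}$ depends only on the type. Give it, and $N$, the measures defined by the lattice volume elements. The map $\Phi\mapsto f(g)=\int_H\Phi(gh)\psi(h)^{-1}dh$ sends $\mathcal S(G)$ onto the space $\mathcal S(X)$ of Schwartz sections of a line bundle on $X$. Put

$$I(t,\Phi)=I(t,f)=\int_{N/N_{x(t)}}f(n\gamma(t))\,\theta(n)^{-1}\,dn .$$

## 3. The Orthogonal Group $SO(2n+1)$: Relevant Double Cosets and Kloosterman Integrals

**(3.1)** Let $G'=SO(V')$, where $V'$ has the ordered basis $z_1,\dots,z_n,z_0,z_{-n},\dots,z_{-1}$ and the quadratic form $y_0^2+\sum_{a>0} y_ay_{-a}$. On the upper unitriangular subgroup $N'$ put

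$$\theta'(u)=\psi(u_{1,2}+\dots+u_{n-1,n}+u_{0,-n}).$$

Types correspond to standard Levi subgroups of $G'$, and parameters to elements of their centers. By [FJ, I.3.2], the relevant double cosets $N'\gamma'N'$ are represented exactly once by the monomial matrices $\gamma'=\gamma'(t)\in G'$ with

$$\gamma'z_a=(-1)^{n-a'}t_a\,z_{-a'}\ \ (1\le a\le k),\qquad \gamma'z_a=(-1)^kz_a\ \ (a=0\text{ or }|a|>k).$$

**(3.2)** Give $N'$ and $N'_{\gamma'}=N'\cap\gamma'N'\gamma'^{-1}$ the measures defined by a Chevalley basis. Let $X'=G'/N'$. The map $\Phi'\mapsto f'(g)=\int_{N'}\Phi'(gu)\theta'(u)^{-1}du$ sends $\mathcal S(G')$ onto a space $\mathcal S(X')$. Put

$$J(t,\Phi')=J(t,f')=\int_{N'/N'_{\gamma'}}f'(u\gamma'(t))\,\theta'(u)^{-1}\,du .$$

## 4. The Main Theorem

**(4.1)** We say that $\Phi$ and $\Phi'$ (or $f$ and $f'$) *match* if $I(t,\Phi)=J(t,\Phi')$ for every type and every parameter. For nonarchimedean $F$, let $b$ be the homomorphism of spherical Hecke algebras dual to $Sp(2n,\mathbf C)\subset GL(2n,\mathbf C)$.

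**MAIN THEOREM.** *Let $n\ge1$ and let $F$ be any local field of characteristic zero.*

(i) *Every $\Phi\in\mathcal S(G)$ matches some $\Phi'\in\mathcal S(G')$, and every $\Phi'$ matches some $\Phi$.*

(ii) *In the unramified situation, of any residual characteristic, every spherical Hecke function $\Phi$ matches $b(\Phi)$.*

For $n=2$ we have $G'=PGSp(4)$, and the four types are the four families of [FJ], up to inversion and a change of basis. The twisted version, for $GSpin(2n+1)$, is Theorem 10.1.

**COROLLARY 4.1.** *For every factorizable Schwartz function $\Phi$ on $G(\mathbb A)$ there is a factorizable Schwartz function $\Phi'$ on $G'(\mathbb A)$ matching it at all places, and conversely. Every such pair satisfies (1).*

PROOF. Existence is the Main Theorem. The left side of (1) unfolds to the integral over the compact set $[N]$ of a sum over $X(K)$. This converges absolutely, since $\int_H|\Phi(gh)|\,dh$ is bounded by a Schwartz function of the matrix $gx_0g^{-1}$. Collect the terms into $N(K)$-orbits. The irrelevant orbits contribute 0, and each $[N_x]$ has volume 1. So the left side is the sum of $\prod_vI(t,\Phi_v)$ over all types and all $K$-rational parameters. In the same way the right side is the sum of $\prod_vJ(t,\Phi'_v)$. ∎

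# CHAPTER II. ORBITAL INTEGRALS ON $SO(4n)$

## 5. The Auxiliary Space and the Exchange of Roots

**(5.1)** Let $V=W\oplus W^*$ be the split quadratic space, with bilinear form $(\ ,\ )$. Choose the basis $u_1,\dots,u_{2n}$ of $W^*$ for which

$$(u_a,w_b)=\varepsilon_a\delta_{b,\bar a},\qquad\varepsilon_a=(-1)^{n+1-a}.$$

Identify $\mathfrak{so}(V)$ with $\Lambda^2V$ by $(v\wedge v')z=(v',z)v-(v,z)v'$. We regard $\xi\in\mathfrak{so}(V)$ also as the linear form $v\wedge v'\mapsto(\xi v,v')$.

We have $G\subset SO(V)$. The element $x(t)$ acts on the $u_a$ by the same formulas (3) as on the $w_a$. Let $\varphi_0\in\mathfrak{gl}(W)$ be the shift $w_a\mapsto w_{a+1}$, $u_a\mapsto u_{a+1}$. Then $\mathfrak n$ is spanned by the $u_a\wedge w_b$ with $a+b\le2n$, and $\theta=\psi\circ\varphi_0\circ\log$.

Given $x$ with $x^2=0$, put $\sigma(v,v')=v\wedge xv'+v'\wedge xv$. When both arguments are the same member of a basis, we always use $v\wedge xv$ in place of $\sigma(v,v)$. The following lemma is immediate from the three-step grading of $\Lambda^2M$.

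**LEMMA 5.1.** *Over any field, let $M$ have basis $v_1,\dots,v_d,xv_1,\dots,xv_d$, with $x^2=0$. The kernel of the derivation $x$ on $\Lambda^2M$ has dimension $d^2$. A basis is given by $xv_a\wedge xv_b$ $(a<b)$ and $\sigma(v_a,v_b)$ $(a\le b)$.*

**(5.2)** Let $Y\subset\mathfrak{so}(V)$ be the $SO(V)$-orbit containing $X$. It has dimension $4n^2-2n$. For $x\in Y$ the kernel $L$ is a Lagrangian subspace, and the stabilizer $H_x$ is $Sp(2n)\ltimes\Lambda^2L$.

The Lie algebra of $H_x$ is spanned by the $\sigma(v,v')$, and $\xi\in\mathfrak{so}(V)$ takes the value $-((x\xi+\xi x)v,v')$ on $\sigma(v,v')$. Hence the solutions $\xi$ of (2) are exactly the extensions of one character $\ell_x$ of $H_x$, given by

$$\ell_x(\sigma(v,v'))=-(v,v').$$

It extends the character of paragraph (2.1).

By a *point* we mean a pair $y=(x,L')$, where $x\in Y$ and $L'$ is a Lagrangian complement of $\ker x$. Let $\mathcal S(Y)$ be the space of Schwartz sections, viewed as functions of $y$ with $f(hy)=\psi(\ell_x(h))f(y)$ for $h\in H_x$. The group acts by $(gf)(y)=f(g^{-1}y)$.

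If $\ker x$ is spanned by basis vectors, we take for $L'$ the span of the others. This defines points $y_0$ and $y(t)=\gamma(t)y_0$ over $x_0$ and $x(t)$.

**(5.3)** Fix $\varphi\in\mathfrak{so}(V)$. A *stage* is the Lie algebra $\mathfrak r$ of a unipotent subgroup $R$, with a preferred basis, on which $\varphi$ is a character. We call $x$ *relevant* for $\mathfrak r$ if $\varphi=\ell_x$ on $\mathfrak r_x$. Given a volume element of $\mathfrak r_x$, we then put

$$O_{\mathfrak r}(y,f)=\int_{R/R_x}f(ry)\,\psi(-\varphi(\log r))\,dr .$$

Unipotent orbits are closed in $\mathfrak{so}(V)$, so this converges absolutely and is continuous in $f$.

A *step* is a pair of stages of one of two kinds.

- A *simple step* consists of $\mathfrak c$ and $\mathfrak c+FP$.
- An *exchange* consists of $\mathfrak c+FP$ and $\mathfrak c+FQ$, where $\mathfrak c$ is a stage, $[P,Q]\in\mathfrak c$, $\varphi(P)=\varphi(Q)=0$ and $\varphi([P,Q])=\pm1$.

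The preferred bases are obtained by adjoining $P$ or $Q$ to that of $\mathfrak c$.

If $x$ is relevant for $\mathfrak c$, then *at most one* stage of an exchange has a stabilizer larger than $\mathfrak c_x$. Otherwise $\mathfrak c_x$ would contain a commutator $[P+c,Q+c']$ of stabilizing elements, on which $\ell_x=0$ and $\varphi=\pm1$.

A step is *good* at $x$ if $x$ is relevant for both stages and one of the two stabilizers is larger than $\mathfrak c_x$. That stabilizer is then $\mathfrak c_x+Fs$, where $s$ has coefficient $\pm1$ on the extra vector $P$ or $Q$. The volume elements $\omega$ and $\omega\wedge s$ are called *compatible*.

**LEMMA 5.2.** *For each step there is a subspace $\mathcal R\subset\mathcal S(Y)\times\mathcal S(Y)$, projecting onto both factors, with the following property. If $(f_1,f_2)\in\mathcal R$, the step is good at $x$, and the volume elements are compatible, then the orbital integral of $f_1$ at $y$ for the first stage equals that of $f_2$ for the second.*

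*For nonarchimedean $F$, the space $\mathcal R$ is stable under the Bernstein center of $SO(V)$. In the unramified situation it contains $(f,f)$ for every $SO(V)(\mathcal O)$-fixed $f$.*

PROOF. For a good simple step the two orbits and their measures coincide, and we take the diagonal.

For an exchange, put $\lambda=O_{\mathfrak c}(y,\cdot)$, $p_s=\exp sP$ and $q_r=\exp rQ$. There is a sign $\epsilon$, independent of $y$, such that

$$\lambda(q_rp_sf)=\psi(\epsilon rs)\,\lambda(p_sq_rf).$$

For $\alpha\in\mathcal S(F)$ let $\hat\alpha(r)=\int\alpha(s)\psi(\epsilon rs)\,ds$. Let $\mathcal R$ be spanned by the pairs

$$f_1=\int\hat\alpha(r)\,q_rf\,dr,\qquad f_2=\int\alpha(s)\,p_sf\,ds .$$

Suppose the larger stabilizer is on the side of $P$. Then $O_{\mathfrak c+FP}=\lambda=\lambda\circ p_s$ and $O_{\mathfrak c+FQ}=\int\lambda\circ q_r\,dr$. Both orbital integrals in question therefore equal $\int\hat\alpha(r)\lambda(q_rf)\,dr$. In the other case, Fourier inversion shows that both equal $\int\alpha(s)\lambda(p_sf)\,ds$.

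The projections are onto by smoothness if $F$ is nonarchimedean. If $F$ is archimedean they are onto by [DM]: a smooth vector in a Fréchet representation of a Lie group is a finite sum of convolutions of smooth vectors with test functions. The Bernstein center commutes with $p_s$ and $q_r$. For the last assertion take $\alpha=1_{\mathcal O}$. ∎

## 6. The Shalika Side

In Sections 6 and 7, $x=x(t)$ and $y=y(t)$, unless a general element of $X$ or $Y$ is specified. The steps that we construct do not depend on the type or on $t$.

**(6.1)** A *cell* is a pair $(a,b)$ with $1\le a<b\le2n$. Cells are ordered componentwise. Two cells are *adjacent* if they agree in one coordinate and differ by 1 in the other. Put $P_{ab}=u_a\wedge u_b$ and $Q_{ab}=w_{\bar a}\wedge w_{\bar b}$.

Let $\mathcal P$ be a lower set and $\mathcal Q$ an upper set of cells. Suppose that they are disjoint and that no cell of one is adjacent to a cell of the other. Then

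$$\mathfrak r(\mathcal P,\mathcal Q)=\mathfrak n+\sum_{\mathcal P}FP_{ab}+\sum_{\mathcal Q}FQ_{ab}$$

is a stage for $\varphi_0$. Indeed, the only brackets needing attention are $[u_a\wedge u_b,\,w_{\bar c}\wedge w_{\bar b}]=\pm u_a\wedge w_{\bar c}$. This lies in $\mathfrak n$ when $a<c$. The value of $\varphi_0$ on it is $\pm1$ if $c=a+1$, and 0 otherwise. For the same reason, replacing a cell of $\mathcal P$ by an adjacent new cell of $\mathcal Q$ is an exchange, provided both pairs of sets satisfy the conditions.

For $2\le d\le4n$ let $\mathfrak r_d=\mathfrak r(\{a+b<d\},\{a+b>d\})$. Thus $\mathfrak r_2=\mathfrak n+\mathfrak u$, where $\mathfrak u=\Lambda^2W$. Put $\mathfrak m=\mathfrak r_{2n}$.

Let $n_d$ be the number of cells with $a+b=d$. To pass from $\mathfrak r_d$ to $\mathfrak r_{d-1}$, we remove the cells of sum $d-1$ from $\mathcal P$ and add those of sum $d$ to $\mathcal Q$. Under adjacency these cells form a path, ordered by $b-a$. If both ends have sum $d-1$, first remove one end by a simple step. Then start from an end of sum $d$ and exchange consecutive pairs. If a cell is left over, add it by a simple step.

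This takes $\max(n_{d-1},n_d)$ steps. The numbers $n_d$ rise to $n_{2n+1}=n$ and then fall. So the chain from $\mathfrak r_{4n}$ to $\mathfrak r_2$ has $\sum n_d+n=2n^2$ steps.

**PROPOSITION 6.1.** *Every step of this chain is good at $x$.*

PROOF. Since $x\in\mathfrak{gl}(W)$, each stabilizer is the sum of $\mathfrak n_x$, a part in $\Lambda^2W$, and a part in $\Lambda^2W^*$. Both $\varphi_0$ and $\ell_x$ vanish on the last two parts. So $x$ is relevant at every stage.

Consider the dimension of the part in $\Lambda^2W$ minus that of the part in $\Lambda^2W^*$. By paragraph (5.3), a step increases this number by 1 if it is good, and leaves it unchanged otherwise. By Lemma 5.1 the number is $-n^2$ for $\mathfrak r_{4n}$ and $n^2$ for $\mathfrak r_2$. As there are $2n^2$ steps, all of them are good. ∎

**(6.2)** For $v=u$ or $w$, and $a,b\in S$, consider the vectors

$$(t_at_b)^{-1}\,xv_a\wedge xv_b\ \ (a<b),\qquad t_a^{-1}\,\sigma(v_a,v_b)\ \ (a\le b). \tag{5}$$

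Each involves one or two root vectors, and no root vector occurs in two of them. So each stabilizer in the chain is spanned by $\mathfrak n_x$ and those vectors (5) which it contains. Give it the wedge product of these vectors with the lattice volume element of $\mathfrak n_x$.

Call a pair $a<b$ *crossing* if $a\le k$ and $b$ is not in the block of $a$. Apart from the $\sigma$'s of crossing pairs, the vectors (5) have coefficients $\pm1$ and are independent of $t$. For a crossing pair, the term with the larger sum of indices is $\pm v_b\wedge v_{\overline{a'}}$, and that sum is at least $2n+2$. Two facts follow.

- Our volume elements are compatible along the chain.
- The space $\mathfrak m_x$ is independent of $t$, and its volume element is the lattice volume element.

**(6.3)** For an arbitrary $x\in X$, choose a basis $v_1,\dots,v_n,xv_1,\dots,xv_n$ of $W$. Give $\mathfrak u_x$ the volume element

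$$\det(v,xv)^{-n}\bigwedge_{a<b}(xv_a\wedge xv_b)\wedge\bigwedge_{a\le b}\sigma(v_a,v_b). \tag{6}$$

This does not depend on the basis, since a change of the $v_a$ by $g\in GL(n)$ multiplies the wedge product by $(\det g)^{2n}$. With this measure define

$$Af(g)=O_{\mathfrak u}(gy_0,f),\qquad g\in G .$$

Then $Af(gh)=\psi(h)Af(g)$ for $h\in H$. The map $A$ commutes with $G$ up to a real power of $|\det|$.

For $x=x(t)$ and $a\le k$, the factor $t_a^{-1}$ occurs $(n-1)+(n-a+1)$ times among the vectors (5) with $v=w$. Also $\det(w_S,xw_S)=\pm\prod t_a$. So the volume element of $\mathfrak u_x$ given by (5) is $D(t)^{-1}$ times (6), where

$$D(t)=\prod_{a\le k}t_a^{\,n-a}.$$

Integration in stages gives

$$O_{\mathfrak r_2}(y,f)=|D(t)|^{-1}\,I(t,Af). \tag{7}$$

## 7. The Orthogonal Side

**(7.1)** Give $u_a$ the weight $n-a$ and $w_a$ the weight $n+1-a$. Then $\mathfrak m$ is the part of $\mathfrak{so}(V)$ of positive weight. For $1\le i<n$ let $\eta_i=\varepsilon_i\,w_{i+1}\wedge w_{\bar i}$. It has weight 0, and it sends $u_i$ to $w_{i+1}$ and $u_{2n-i}$ to $-w_{\bar i}$. Put

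$$g_0=\exp\sum_{i<n}\eta_i,\qquad g_k=\exp\sum_{k<i<n}\eta_i,\qquad\varphi_1=g_0^{-1}\varphi_0\,g_0,\qquad\hat y=g_k^{-1}y,\qquad \hat x=g_k^{-1}xg_k.$$

The elements $g_0,g_k$ are integral and normalize $\mathfrak m$. For $n\geq 2$, the operator $\varphi_1$ differs from $\varphi_0$ only in

$$\varphi_1u_{n-1}=u_n+w_{n+1},\qquad\varphi_1u_n=u_{n+1}+w_{n+2}.$$

As linear forms they differ only on $u_{n-1}\wedge u_n$. The space $\mathfrak m_{\hat x}=g_k^{-1}\mathfrak m_xg_k$ is independent of $t$, and we give it the lattice volume element.

**LEMMA 7.1.** *The element $\hat x$ is relevant for $(\mathfrak m,\varphi_1)$, and $O_{\mathfrak m,\varphi_1}(\hat y,f)=O_{\mathfrak m,\varphi_0}(y,g_0f)$.*

PROOF. We have $g_0\hat y=\exp(\eta)y$, where $\eta$ is the sum of the $\eta_i$ with $i\le k$. It suffices to show that $\eta\in\mathfrak u_x+(\mathfrak u\cap\mathfrak m)$. Indeed, $\mathfrak u$ is abelian, $\ell_x$ vanishes on $\mathfrak u_x$, $\varphi_0$ vanishes on $\mathfrak u$, and unipotent automorphisms preserve measures.

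Now $\eta_i$ is a multiple of $w_{i+1}\wedge xw_{i'}$, with a coefficient that is constant on each block $[p,r]$. The sum over $p\le i<r$ is therefore a combination of $\sigma$'s, and lies in $\mathfrak u_x$. If $r<n$, then $\eta_r$ is congruent modulo $\mathfrak u_x$ to a multiple of $w_p\wedge xw_{r+1}$. This is zero if $r=k$, and has positive weight otherwise. ∎

**(7.2)** For the rest of this section $\varphi=\varphi_1$. Put

$$e_a=u_a\ \ (a<n),\qquad e_n=u_n+w_{n+1},\qquad E_0=\langle e_1,\dots,e_{n-1}\rangle,\qquad E=E_0+Fe_n .$$

Embed $V'$ in $V$ by $z_a=w_a$, $z_0=u_n-w_{n+1}$, $z_{-a}=(-1)^{n-a}u_{\bar a}$. Then $E^\perp=E_0\oplus V'$, $G'\subset SO(V)$, and $\theta'=\psi\circ\varphi_1\circ\log$ on $N'$.

Let $\mathfrak u'$ be spanned by the $u_a\wedge v$ with $a<n$ and $v\perp u_1,\dots,u_a$. On such a vector $\varphi_1$ takes the value $(e_{a+1},v)$. The group $G'$ normalizes $U'=\exp\mathfrak u'$ and preserves this character. Put $\mathfrak r'=\mathfrak n'+\mathfrak u'$.

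Let $V''$ be the span of the $u_a,w_a$ with $k<a\le2n-k$. On $V''^\perp$ we have $\hat x=x$. On $V''$ the operator $\hat x$ is integral, independent of $t$, and of weight 1. For $k<a\le n$ we have $g_ke_a=u_a+w_{a+1}$, and hence

$$\hat xe_a=w_a\ \ (a-k\text{ odd}),\qquad\hat xe_a=u_{a-1}-w_a\ \ (a-k\text{ even}). \tag{8}$$

In particular $(\hat xE,E)=0$ and $\hat x$ is injective on $E$.

**(7.3)** We now join $\mathfrak m$ to $\mathfrak r'$. In the basis of $\mathfrak m$ replace $u_n\wedge w_c$ by $z_0\wedge w_c$ for $c\le n$. This is a unimodular change. First remove $w_1\wedge w_{2n}$ by a simple step, labelled $(i,j)=(0,1)$. Then, for $i=1,\dots,n-1$ and for $j=i+1,i,\dots,1$ in turn, replace

$$Q=w_j\wedge w_{\overline{i+1}}\qquad\text{by}\qquad P=u_i\wedge u_{\bar j}.$$

The final result is $\mathfrak r'$. We have $[P,Q]=\pm u_i\wedge w_{\overline{i+1}}$, on which $\varphi_1=\pm1$. So these are exchanges, once we know that the intermediate spaces are stages.

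For $i<n-1$ the intermediate spaces have the form $\mathfrak r(\mathcal P,\mathcal Q)$. The cell $(n-1,n)$ is maximal in $\mathcal P$, so $\varphi_1$ is a character as well as $\varphi_0$.

For $i=n-1$ each intermediate space is, for some $0\le j\le n$, the sum of the two subalgebras

$$\Big\{\sum_{a<n}u_a\wedge v_a\in\mathfrak u':\ v_{n-1}\perp W_j\Big\}\qquad\text{and}\qquad\mathfrak n'+W_j\wedge e_n .$$

The form $\varphi_1$ is a character of each. The second preserves $W_j$ and maps $e_n$ into $W_j$. Hence it normalizes the first and preserves its character.

**PROPOSITION 7.2.** *Every step of this chain is good at $\hat x$.*

PROOF. Put $h=i+1$. At the step $(i,j)$, the common subalgebra $\mathfrak c$ contains all $u_a\wedge v\in\mathfrak u'$ with $a<i$, and all $w_c\wedge w_{\bar a}$ with $c\le a$ and $h<a\le n$. In each case we exhibit a stabilizing element outside $\mathfrak c$. Here $\sigma$ is formed with $\hat x$.

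*Case 1: $j\le k$ and $j'\le i$.* Take $t_j^{-1}\sigma(u_{j'},u_i)$. One term is $\pm P$. The other term is present only if $j'<i$. It is a multiple of $u_{j'}\wedge\hat xu_i\in\mathfrak c$.

*Case 2: $j\le k$ and $j'\ge h$.* Then $h$ is in the block of $j$. Take $t_j^{-1}\sigma(w_j,w_{h'})$. One term is $\pm Q$. The other term is present only if $j'>h$. It is $\pm w_{h'}\wedge w_{\overline{j'}}$, which lies in $\mathfrak c$ because $h'\le j'$.

*Case 3: $j>k$.* Take $\hat xe_j\wedge\hat xu_{\bar h}$. By (8), $(\hat xu_{\bar h},e_h)=\pm1$. Comparing weights, we get $\hat xu_{\bar h}=\pm w_{\bar h}+c\,u_{\bar h-1}$ with $c\in\mathbf Z$, where $z_0$ replaces $u_n$ if $h=n$. Expanding by (8), our element is $\pm Q$ plus an integral element of $\mathfrak m\cap\mathfrak r'\subset\mathfrak c$.

It remains to prove relevance, by induction from $\mathfrak m$. In Cases 2 and 3 the new stabilizer is $\mathfrak c_{\hat x}$, by paragraph (5.3), so there is nothing to check. In Case 1 it acquires the element $\sigma(u_{j'},u_i)$. On this element $\ell_{\hat x}$ vanishes because $E_0$ is isotropic, and $\varphi_1$ vanishes because $(\hat xE,E)=0$. ∎

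**(7.4)** Let $Y'$ be the set of all $x\in Y$ which are injective on $E$ and satisfy $(xE,E)=0$. For $x\in Y'$ we have $xE\cap E=0$. So $xe_1,\dots,xe_n$ give a basis of a maximal isotropic subspace of $E^\perp/E_0=V'$. Modulo unitriangular changes of basis, this is a point $\pi(x)$ of $G'/N'$. As origin we use the basis $((-1)^{a-1}z_a)_{1\le a\le n}$.

**LEMMA 7.3.**

(i) *Every $x\in Y$ which is relevant for $\mathfrak u'$ lies in $Y'$.*

(ii) *For $x\in Y'$, the $\sigma(u_a,u_b)$ with $a\le b<n$ form a basis of $\mathfrak u'_x$. This holds over any field.*

(iii) *The group $U'G'$ is transitive on $Y'$, and the fibers of $\pi$ are the $U'$-orbits.*

PROOF. (i) There is a solution $\xi\in\mathfrak{so}(V)$ of (2) which agrees with $\varphi_1$ on $\mathfrak u'$. The vectors $v_a=\xi^{a-1}e_1$ $(a\le n)$ then differ from the $e_a$ by a unitriangular change. For $a,b<n$, equation (2) gives

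$$(xv_{a+1},v_b)-(xv_a,v_{b+1})=(v_a,v_b)=0 .$$

So $(xv_a,v_b)$ depends only on $a+b$. Being alternating, it vanishes.

Suppose $xv=0$ for some nonzero $v\in E$. Some $v'=\xi^jv$ lies in $E\setminus E_0$, and so is anisotropic. By (2), $\xi xv'$ is $0$ if $j$ is even and $v'$ if $j$ is odd. But (2) also gives $(v',v')=2(\xi xv',v')$. In both cases $(v',v')=0$, a contradiction.

(ii) The elements listed lie in $\mathfrak u'_x$. Conversely, let $\nu\in\mathfrak u'_x$ and $v\perp E_0+xE_0$. Since $\nu E_0^\perp\subset E_0$, both $\nu v$ and $x\nu v=\nu xv$ lie in $E_0$. Hence $\nu v=0$. Thus $\nu$ lies in $\Lambda^2(E_0+xE_0)$ as well as in $E_0\wedge V$, and Lemma 5.1 applies.

(iii) Fix $x\in Y'$. Consider the $n$-tuples in $V$ which have the same Gram matrix as $(e_a)$ and project to a basis of a Lagrangian subspace of the symplectic space $V/L$. The group $H_x$ is transitive on these tuples: $Sp(2n)$ is transitive on the projections, and two lifts with the same Gram matrix differ by an element of $\Lambda^2L$. So any two elements of $Y'$ are conjugate by an element fixing $E$ pointwise. Such an element lies in $U'G'$.

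The map $\pi$ is $U'$-invariant and $G'$-equivariant. Hence the image of $(U'G')_x$ in $G'$ lies in a conjugate of $N'$. It suffices to show that this image has dimension $n^2$.

An element of $\mathfrak{so}(V)$ can send the $e_a$ to arbitrary vectors of $E^\perp$, and $E^\perp$ maps onto the dual of $xE$. So the equations $(xe_a,e_b)=0$ are independent, and $\dim Y'=4n^2-2n-\binom n2$. By (ii), the image has dimension

$$\dim U'+\dim G'-\tbinom n2-\dim Y'=3n(n-1)+(2n^2+n)-(4n^2-2n)=n^2.\qquad∎$$

**(7.5)** Put $x^\flat=\sum_{a\le n}\pm w_a\wedge l_a$, where $l_a=w_{\bar a}$ for $a<n$ and $l_n$ is $u_n$ or $w_{n+1}$. The signs are fixed by $x^\flat e_a=(-1)^{a-1}w_a$. The two choices of $l_n$ give kernels in the two families of Lagrangian subspaces, and we take the choice for which $x^\flat\in Y$. Let $y^\flat$ be the point over $x^\flat$ defined in paragraph (5.2).

**LEMMA 7.4.** *There are $u\in U'$, and $h$ in the stabilizer of $\gamma'(t)x^\flat\gamma'(t)^{-1}$, such that $\hat y=uh\gamma'(t)y^\flat$ and $\varphi_1(\log u)+\ell(h)=0$.*

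PROOF. First let $k=0$, so that $\gamma'=1$. By (8), $\pi(\hat x)=\pi(x^\flat)$. So there are $u,h$ with $\hat y=uhy^\flat$. By relevance, the number $c=\varphi_1(\log u)+\ell(h)$ does not depend on their choice.

Let $\rho(s)$ act by $s^j$ on vectors of weight $j$. It multiplies $\hat x$ and $x^\flat$ by $s$ and preserves both complements. Conjugating $u$ and $h$ by $\rho(s)$ therefore gives another choice, for which the number is $sc$. Hence $c=0$.

In general, both $\hat y$ and $\gamma'(t)y^\flat$ are direct sums along $V''^\perp\oplus V''$. The components on $V''^\perp$ are equal, by (3) and the definition of $\gamma'(t)$. The components on $V''$ are the points $\hat y$ and $y^\flat$ of the case just treated, in rank $n-k$. (In both comparisons the choice between $u_n$ and $w_{n+1}$ is forced by membership in $Y$.) The group $U'$ of $V''$ is contained in $U'$, with the same character, and the lemma follows. ∎

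**(7.6)** For $x\in Y'$ give $\mathfrak u'_x$ the volume element $\bigwedge_{a\le b<n}\sigma(u_a,u_b)$. This choice is equivariant under $U'G'$. Define

$$Bf(g)=O_{\mathfrak u'}(gy^\flat,f),\qquad g\in G'.$$

The map $B$ commutes with $G'$. By Proposition 7.2 and Lemma 7.4 with $k=0$, the element $x^\flat$ is relevant for $\mathfrak r'$. Its stabilizer maps onto $N'$ by Lemma 7.3. Hence $Bf(gu)=\theta'(u)Bf(g)$ for $u\in N'$.

**PROPOSITION 7.5.** *Let $\omega$ be the volume element of $\mathfrak r'_{\hat x}$ obtained from that of $\mathfrak m_{\hat x}$ by compatibility. Then*

$$O_{\mathfrak r'}(\hat y,f)=|D(t)|^{-1}\,J(t,Bf). \tag{9}$$

PROOF. By Lemmas 7.3 and 7.4 there is an exact sequence

$$0\to\mathfrak u'_{\hat x}\to\mathfrak r'_{\hat x}\to\mathfrak n'_{\gamma'}\to0.$$

Let $\omega_1$ be the volume element defined by those of the outer terms. For $\omega_1$, Lemma 7.4 and integration in stages show that the orbital integral is $J(t,Bf)$. So we must prove that $\omega=D(t)^{-1}\omega_1$.

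The element $D(t)^{-1}\omega_1$ is obtained from $\omega_1$ by replacing each $\sigma(u_a,u_b)$, $a\le b<n$, by $t_a^{-1}\sigma(u_a,u_b)$. In Proposition 7.2, the stabilizing elements are independent of $t$, except for the $t_a^{-1}\sigma(u_a,u_b)$ with $(a,b)$ crossing. Each of these is adjoined exactly once, at the step $(b,a')$, and none involves a vector $Q$.

Thus $\mathfrak r'_{\hat x}$ is the direct sum of the span of these vectors and a space independent of $t$. Both $\omega$ and $D(t)^{-1}\omega_1$ are the wedge product of these vectors with a constant volume element of that space. It therefore suffices to treat the case where all $t_a=1$.

In that case $\omega$ is the lattice volume element, because the stabilizing elements are integral and have coefficient $\pm1$ on $P$ or $Q$. By Lemma 7.3(ii), applied modulo every prime, the $\sigma(u_a,u_b)$ are a $\mathbf Z$-basis of $\mathfrak u'_{\hat x}(\mathbf Z)$, and $[\mathfrak u'(\mathbf Z),\hat x]$ is a saturated sublattice. Saturation implies that every integral element of $\mathfrak n'_{\gamma'}$ has an integral lift to $\mathfrak r'_{\hat x}$. So $\omega_1$ is also the lattice volume element. ∎

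# CHAPTER III. PROOF OF THE MAIN THEOREM

## 8. Smooth Transfer

**(8.1)** We first determine the images of $A$ and $B$.

**LEMMA 8.1.** *We have $A\mathcal S(Y)=\mathcal S(X)$ and $B\mathcal S(Y)=\mathcal S(X')$.*

PROOF. Up to the maximal compact subgroup, every $x\in X$ has the form $xw_{n+i}=s_iw_i$, $xw_i=0$ $(i\le n)$. We use two facts.

(a) The entries of $x$ are polynomial functions on $Y$ which are constant on the orbit $Ux$, where $U=\exp\mathfrak u$.

(b) The matrix unit in position $(i,n+i)$ centralizes $x$, and $\ell_x$ takes the value $s_i^{-1}$ on it.

Let $F$ be nonarchimedean. On the support of $Af$, the $|s_i|$ are bounded above by (a). They are bounded below by (b) and smoothness. So $Af\in\mathcal S(X)$.

Let $F$ be archimedean. Equivariance, continuity and the moderate growth of $\mathcal S(Y)$ give

$$|Af|\le C(f)\max_i(|s_i|,|s_i|^{-1})^d,$$

where $C$ is a continuous seminorm and $d$ is independent of $f$. Apply this bound to polynomial multiples of $f$, using (a), and to derivatives of $f$, using (b). We gain arbitrary powers of $\max|s_i|$ and of $\max|s_i|^{-1}$. So $Af$ and all its derivatives decrease rapidly.

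For $B$, use the Iwasawa decomposition, with torus part $a$ acting by $a_i$ on $z_i$. The role of (a) is played by the vectors $xe_1\wedge\dots\wedge xe_j\in\Lambda^jV'$, of norm $|a_1\cdots a_j|$. The role of (b) is played by the simple root vectors, on which the character takes the values $\pm\alpha(a)^{-1}$. The maximum of the $|a_1\cdots a_j|$ and the $|\alpha(a)|^{-1}$ dominates a positive power of $\|a\|$. So the same argument applies.

Finally, $UX$ and $Y'$ are locally closed submanifolds of $Y$, so their Schwartz sections extend to $Y$ (see [AG] for archimedean $F$). They are bundles of affine spaces over $X$ and $X'$, and integration along the fibers is surjective. ∎

**(8.2)** Compose the relations of Lemma 5.2 along the chain from $\mathfrak r_2$ to $\mathfrak m$, then the translation by $g_0$ in Lemma 7.1, and then the relations along the chain from $\mathfrak m$ to $\mathfrak r'$. We obtain a subspace $\mathcal R\subset\mathcal S(Y)\times\mathcal S(Y)$ which projects onto both factors. It also has the two properties in the last paragraph of Lemma 5.2. By Propositions 6.1 and 7.2, Lemma 7.1, and formulas (7) and (9),

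$$(f_1,f_2)\in\mathcal R\quad\Longrightarrow\quad Af_1\text{ and }Bf_2\text{ match}. \tag{10}$$

Together with Lemma 8.1, this proves part (i) of the Main Theorem.

## 9. The Hecke Algebra

We now work in the unramified situation.

**(9.1)** Let $1_X$, $1_{X'}$ and $1_Y$ be the spherical sections which are supported on the integral orbit of the base point and equal 1 there. The functions $A1_Y$ and $B1_Y$ are spherical. The proof of Lemma 8.1 shows that on their supports all the $s_i$, respectively all the $a_i$, are units. So they are multiples of $1_X$ and $1_{X'}$.

By Lemma 5.1, the lattice $[\mathfrak u(\mathcal O),x_0]$ is saturated. So for $\nu\in\mathfrak u$, the conjugate $x_0+[\nu,x_0]$ is integral only if $\nu\in\mathfrak u(\mathcal O)+\mathfrak u_{x_0}$. Hence $A1_Y=1_X$.

Take the regular type with all $t_a=1$. Then $I(t,1_X)=1$, because the decomposition (4) is integral when $x$ is integral and $\Delta_j$ is a unit. Also $J(t,1_{X'})=1$, by the Bruhat decomposition over $\mathcal O$. Since $(1_Y,1_Y)\in\mathcal R$, (10) gives $B1_Y=1_{X'}$. This proves the fundamental lemma for the unit element.

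**(9.2)** We use three known facts.

(F1) Let a unipotent group act algebraically on a variety with an equivariant line bundle, as above. A compactly supported smooth section whose integrals over all relevant orbits vanish has image zero in the twisted coinvariants [BZ, §6].

(F2) Let $\Lambda$ be the cocharacter lattice of a split group, and $\mathcal I$ the Iwahori subgroup containing $N(\mathcal O)$. Call a torus element $a$ *dominant* if $aN(\mathcal O)a^{-1}\subset N(\mathcal O)$. The elements $\Theta_a=\delta^{1/2}(a)1_{\mathcal Ia\mathcal I}/\operatorname{vol}\mathcal I$, for dominant $a$, extend to an embedding of $\mathbf C[\Lambda]$ in the Iwahori–Hecke algebra. The Weyl invariants form its center, and act on spherical vectors through the Satake isomorphism [HKP]. They form a factor of the Bernstein center, whose action is compatible with normalized Jacquet functors [B].

(F3) The Iwahori-fixed vectors of $\mathcal S(X')$ form a free module of rank one over $\mathbf C[\Lambda']$ [CS].

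Here $\Lambda$ and $\Lambda'$ will denote the lattices of $G$ and $G'$. The map $a\mapsto a^*=(a_i/a_{\bar i})_{i\le n}$ gives a homomorphism $b:\mathbf C[\Lambda]\to\mathbf C[\Lambda']$. On invariants it is the homomorphism of paragraph (4.1). The modular characters satisfy $\delta(a)=\delta'(a^*)$.

**(9.3)** Let $z$ belong to the center of the Iwahori–Hecke algebra of $SO(V)$, viewed as a Laurent polynomial in $Z_1,\dots,Z_{2n}$. Since $A$ factors through the Jacquet module along $U$, we have

$$A(zf)=z_GAf,\qquad z_G(Z)=z(q^cZ),$$

for a fixed real number $c$.

By Lemma 7.3 and (F1), $B$ identifies the twisted $U'$-coinvariants of $\mathcal S(Y)$ with $\mathcal S(X')$. So $B(zf)=T_zBf$ for a $G'$-endomorphism $T_z$ of $\mathcal S(X')$.

We claim that *if $f$ and $f'$ match, then so do $z_Gf$ and $T_zf'$.* Choose $(f_1,f_2)\in\mathcal R$ with $Af_1=f$. Then $(zf_1,zf_2)\in\mathcal R$, so $z_Gf$ matches $T_zBf_2$. By (F1), $Bf_2-f'$ is zero in the twisted $N'$-coinvariants. The same then holds for $T_z(Bf_2-f')$, and the claim follows.

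**PROPOSITION 9.1.** *On Iwahori-fixed vectors, $T_z$ acts by $b(z_G)$.*

PROOF. We use the regular type. By (4), the Iwahori orbit of $x(1)$ is the union of the $N(\mathcal O)$-orbits of the $x(t)$ with $t\in(\mathcal O^\times)^n$. Let $\phi$ be the restriction of $1_X$ to this orbit. For dominant $a$,

$$\Theta_a\phi=\delta^{1/2}(a)\sum_{u\in N(\mathcal O)/aN(\mathcal O)a^{-1}}ua\phi .$$

The group $N$ acts freely on the regular set. So this function equals $\delta^{1/2}(a)$ on the sets $N(\mathcal O)\gamma(t)$ with $a^*t\in(\mathcal O^\times)^n$, and vanishes off their $H$-translates. In particular it depends only on $a^*$. As $\Theta_a$ is invertible, it follows that

$$\ker b\ \text{ annihilates }\ \phi. \tag{11}$$

The regular orbital integral of $\Theta_a\phi$ is $\delta^{1/2}(a)$ times the characteristic function of $\{t:a^*t\in(\mathcal O^\times)^n\}$. Its other orbital integrals vanish. The same computation applies to the restriction $\phi'$ of $1_{X'}$ to the Iwahori orbit of $\gamma'(1)$. Hence $\Theta_a\phi$ matches $\Theta_{a^*}\phi'$. For sufficiently dominant $a$, it follows that $z_G\Theta_a\phi$ matches $b(z_G)\Theta_{a^*}\phi'$.

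By (F3), $T_z$ acts on Iwahori-fixed vectors by some $p\in\mathbf C[\Lambda']$. By the claim above, $(p-b(z_G))\Theta_{a^*}\phi'$ has vanishing orbital integrals. For sufficiently dominant $a$, distinct monomials contribute nonzero functions of $t$ with disjoint supports. Therefore $p=b(z_G)$. ∎

**(9.4)** If $z=\sum_i(Z_i^j+Z_i^{-j})$, then $b(z_G)$ is $q^{cj}+q^{-cj}$ times the corresponding power sum for $G'$. These power sums generate the Hecke algebra of $G'$. So, given a spherical Hecke function $\Phi$ on $G$, we can choose $z$ with $b(z_G)=b(\Phi)$.

The section $1_X$ is a multiple of the $G(\mathcal O)$-average of $\phi$. So (11) and paragraph (9.1) give

$$\Phi*1_X=z_G1_X=A(z1_Y).$$

Proposition 9.1 gives

$$b(\Phi)*1_{X'}=B(z1_Y).$$

Since $z1_Y$ is spherical, these two sections match by (10). They are the images of $\Phi$ and $b(\Phi)$ in $\mathcal S(X)$ and $\mathcal S(X')$. This completes the proof of the Main Theorem. ∎

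## 10. Twisted Shalika Characters

**(10.1)** Let $\chi$ be a character of $F^\times$. Define $I_\chi$ by using $\chi(\det g)\psi(\operatorname{tr}M)$ in place of $\psi(h)$. For $\Phi'$ on $GSpin(2n+1)$ and a lift $\tilde\gamma'(t)$ of $\gamma'(t)$, define $J_\chi$ as in paragraph (3.2), with a further integration over the center against $\chi^{-1}$.

**THEOREM 10.1.** *There are lifts $\tilde\gamma'(t)$, algebraic in $t$ over $\mathbf Q$, for which part (i) of the Main Theorem holds for $I_\chi$ and $J_\chi$. If $\chi$ is unramified, part (ii) holds for the homomorphism dual to $GSp(2n,\mathbf C)\subset GL(2n,\mathbf C)$. Consequently the twisted form of Corollary 4.1 holds.*

PROOF. The group $GSpin(V)$ acts on $\Lambda W$. It contains $GSpin(V')$, and it contains $GL(W)$ with its natural action. The similitude character $\nu$ restricts to $\det$ on $GL(W)$.

Add to each point $(x,L')$ a nonzero pure spinor $s$ for $\ker x$, and require sections to satisfy $f(x,L',cs)=\chi(c)f(x,L',s)$. To $y_0$ attach $w_1\wedge\dots\wedge w_n$, on which $H$ acts by $\det g$. To $y^\flat$ attach the image of this spinor under an integral lift of a signed permutation carrying $x_0$ to $x^\flat$.

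Unipotent subgroups lift canonically, and a unipotent element fixing $x$ fixes $s$. Let $\tilde\gamma'(t)$ be the unique lift for which Lemma 7.4 holds with the spinors included, $h$ being taken unipotent. Chapter II and Section 8 then apply unchanged, and give (i).

The stabilizer of $(x,s)$ is isomorphic to $H_x$, which has no nontrivial algebraic homomorphism to $GL(1)$. So Lemma 7.4 gives $\nu(\tilde\gamma'(t))=\pm\det\gamma(t)$. If $\chi$ is unramified, write $\chi=\mu^2$ with $\mu$ unramified. Then

$$I_\chi(t,\Phi)=\mu(\det\gamma(t))\,I\big(t,\Phi\cdot\mu^{-1}\!\circ\det\big),\qquad J_\chi(t,\Phi')=\mu(\det\gamma(t))\,J(t,\Phi''),$$

where $\Phi''$ is the integral of $\Phi'\cdot\mu^{-1}\!\circ\nu$ over the center. The homomorphism of Hecke algebras commutes with these twists, and becomes $b$ after integration over the center. So (ii) follows from the untwisted case. ∎

# REFERENCES

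[AG] A. Aizenbud and D. Gourevitch, *Schwartz functions on Nash manifolds*, Int. Math. Res. Not. (2008).

[B] J. Bernstein, *Le "centre" de Bernstein* (rédigé par P. Deligne), in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BZ] J. Bernstein and A. Zelevinsky, *Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field*, Russian Math. Surveys 31 (1976).

[CS] K. Y. Chan and G. Savin, *Iwahori component of the Gelfand–Graev representation*, Math. Z. 288 (2018).

[DM] J. Dixmier and P. Malliavin, *Factorisations de fonctions et de vecteurs indéfiniment différentiables*, Bull. Sci. Math. 102 (1978).

[FJ] S. Friedberg and H. Jacquet, *The fundamental lemma for the Shalika subgroup of $GL(4)$*, Mem. Amer. Math. Soc. 124 (1996), no. 594.

[GRS] D. Ginzburg, S. Rallis and D. Soudry, *The descent map from automorphic representations of $GL(n)$ to classical groups*, World Scientific, 2011.

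[HKP] T. Haines, R. Kottwitz and A. Prasad, *Iwahori–Hecke algebras*, J. Ramanujan Math. Soc. 25 (2010).

[JS] H. Jacquet and J. Shalika, *Exterior square $L$-functions*, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.

[JNQ] D. Jiang, C. Nien and Y. Qin, *Symplectic supercuspidal representations of $GL(2n)$ over $p$-adic fields*, Pacific J. Math. 245 (2010), 273–313.

[JQ] D. Jiang and Y. Qin, *Residues of Eisenstein series and generalized Shalika models for $SO_{4n}$*, J. Ramanujan Math. Soc. 22 (2007).

[MR1] Z. Mao and S. Rallis, *The induced Weil representation and the Shalika period*, Pacific J. Math. 191 (1999), 313–327.

[MR2] Z. Mao and S. Rallis, *A relative trace identity between $GL_{2n}$ and $\widetilde{Sp}_n$*, Duke Math. J. 152 (2010), 207–255.

[MW] Z. Mao and C. Wan, *The unit and spherical Hecke fundamental lemmas for the Friedberg–Jacquet comparison*, arXiv:2611.39863.

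[MWZ] Z. Mao, C. Wan and L. Zhang, *BZSV duality for some strongly tempered spherical varieties*, arXiv:2310.17837.
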